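\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Mass-critical ZK equations at the threshold]{Global existence at the ground state mass for the mass-critical Zakharov-Kuznetsov equations in dimensions three and four}
\author{Claude}
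\date{Autonomous unpublished manuscript}

\begin{abstract}
For the mass-critical Zakharov-Kuznetsov equation
\[
\partial_t u+\partial_{x_1}(\Delta u+f(u))=0,\quad x\in\R^d,
\]
with $d=2,3,4$ and $f(u)=u^3$, $|u|^{4/3}u$, $u^2$ respectively, we show that every $H^1$ solution whose mass does not exceed that of the ground state is global. Unless it is a soliton, it satisfies $\liminf_{t\to\pm\infty}\|\nabla u(t)\|_{L^2}^2\le K_dE(u)$, where $K_d$ depends only on $d$. In particular, minimal mass blow-up does not occur in dimensions three and four. The bound is new also for $d=2$, and it holds as an a priori estimate for every $d\ge2$. The proof uses no numerical input. It rests on a virial functional which bounds from below the energy radiated by the soliton.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
We study real-valued solutions of
\begin{equation}\label{equ:ZK}
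\partial_t u+\partial_{x_1}(\Delta u+f(u))=0,\quad x=(x_1,x')\in\R\times\R^{d-1},\quad d\ge2,
\end{equation}
where $f(u)=|u|^{p-1}u$ and $p=1+\frac4d$. For $d=4$ we also allow $f(u)=u^2$. The mass and the energy are
\[
M(u)=\int u^2,\qquad E(u)=\int e(u),\qquad e(u)=\frac12|\nabla u|^2-F(u),\qquad F(u)=\frac{uf(u)}{p+1}.
\]
The scaling $u\mapsto\lambda^{d/2}u(\lambda^3t,\lambda x)$ preserves both the equation and the mass. A local theory in the energy space is available for the three models
\begin{equation}\label{equ:models}
(d,f)=(2,u^3),\qquad (d,f)=(3,|u|^{\frac43}u),\qquad (d,f)=(4,u^2),
\end{equation}
see \cite{RV}, \cite{LR} and \cite{HK} respectively. In each case, $u_0\in H^1$ generates a solution in $C([0,T];H^1)$, unique in a suitable class, with $T$ depending only on $\|u_0\|_{H^1}$. Hence a finite maximal time $T$ forces $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$. A \emph{soliton} is an image of the solution $Q(x_1-t,x')$ under scaling, translations and, if $f$ is odd, change of sign. By the sharp Gagliardo-Nirenberg inequality \cite{W83},
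\begin{equation}\label{est:GN}
2E(g)\ge\bigg(1-\Big(\frac{M(g)}{M(Q)}\Big)^{\frac2d}\bigg)\|\nabla g\|_{L^2}^2,\quad\mbox{for any } g\in H^1.
\end{equation}
Moreover, if $M(g)\le M(Q)$ and $E(g)=0$, then $g$ is zero or the initial value of a soliton. Thus solutions with $M(u)<M(Q)$ are global and bounded in $H^1$. The bound degenerates as $M(u)\uparrow M(Q)$, and gives nothing at the threshold.

We prove that global existence persists at the threshold. Along a sequence of times, the energy controls the gradient with a constant that does not degenerate.

\begin{theorem}\label{thm:main}
Let $(d,f)$ be as in \eqref{equ:models}. There exists $K_d>0$ such that, for any $u_0\in H^1(\R^d)$ with $\|u_0\|_{L^2}\le\|Q\|_{L^2}$, the corresponding solution $u$ of \eqref{equ:ZK} exists for all $t\in\R$. Moreover, either $u$ is a soliton, or
\begin{equation}\label{est:main}
\liminf_{t\to+\infty}\|\nabla u(t)\|_{L^2}^2\le K_dE(u_0)\quad\mbox{and}\quad
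\liminf_{t\to-\infty}\|\nabla u(t)\|_{L^2}^2\le K_dE(u_0).
\end{equation}
In particular, no solution of mass $M(Q)$ satisfies $\|\nabla u(t)\|_{L^2}\to\infty$, in finite or in infinite time.
\end{theorem}

This follows from an a priori estimate valid in all dimensions. It concerns \emph{admissible} solutions, that is, solutions obeying the local conservation laws of mass and energy (Definition~\ref{def:adm}). The solutions in Theorem~\ref{thm:main} are admissible by Lemma~\ref{le:adm}.

\begin{theorem}\label{thm:apriori}
For any $d\ge2$ there exists $K_d>0$ with the following property. Let $u$ be an admissible solution of \eqref{equ:ZK} on $[0,T)$ with $M(u)\le M(Q)$ and $E(u)>0$. Assume that $T=\infty$ or that $\|\nabla u(t)\|_{L^2}$ is unbounded on $[0,T)$. Then
\[
\inf_{0\le t<T}\|\nabla u(t)\|_{L^2}^2\le K_dE(u).
\]
\end{theorem}

\begin{remark}
Estimate \eqref{est:main} is stronger than the absence of blow-up. Since $E(Q)=0$, it shows that a solution with $M(u)\le M(Q)$ which stays, for all large times and up to symmetries, in a small fixed $H^1$ neighborhood of $Q$ is a soliton. No decay or symmetry of the data is assumed.
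\end{remark}

\begin{remark}
We do not prove that $\sup_t\|\nabla u(t)\|_{L^2}<\infty$ when $M(u)=M(Q)$, so growth along a sequence of times is not excluded. Outside the models \eqref{equ:models}, Theorem~\ref{thm:apriori} is only an a priori estimate, as we do not construct solutions.
\end{remark}

\subsection{Previous results}
For the mass-critical nonlinear Schr\"odinger equation, the pseudo-conformal symmetry produces a blow-up solution at the threshold mass, and Merle \cite{Merle} proved its uniqueness. For the mass-critical gKdV equation, which is the case $d=1$ of \eqref{equ:ZK}, Martel-Merle \cite{MM2} excluded such solutions under a decay assumption. Martel-Merle-Rapha\"el \cite{MMR} then constructed one in $H^1$. Hence Theorem~\ref{thm:apriori} fails for $d=1$.

For the 2D cubic Zakharov-Kuznetsov equation, blow-up slightly above the threshold was obtained by Farah-Holmer-Roudenko-Yang \cite{FHRY}. The flow near the soliton was described by Chen-Lan-Yuan \cite{CLY1} and Bozgan-Ghoul-Masmoudi-Yang \cite{BGMY}. The work closest to ours, and our starting point, is Chen-Lan-Yuan \cite{CLY2}. They showed that for $d=2$ no $H^1$ solution of mass $M(Q)$ satisfies $\|\nabla u(t)\|_{L^2}\to\infty$. Their proof depends on a spectral property of a two-dimensional virial operator, which was checked numerically in \cite{FHRY} (see also \cite{HR}). Finite energy is essential, since Lan-Yuan \cite{LY} constructed a minimal mass blow-up solution in $H^{7/9}(\R^2)$.

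For $d=3$ and $d=4$, global existence in $H^1$ is proved in Linares-Ramos \cite{LR} and Herr-Kinoshita \cite{HK} for small mass, and \eqref{est:GN} extends it to $M(u)<M(Q)$. Klein-Roudenko-Stoilov \cite{KRS} derived the blow-up law formally in every dimension and simulated the 3D equation. To our knowledge, the threshold case was open for $d\ge3$, and \eqref{est:main} was not known in any dimension.

\subsection{Strategy of the proof}
In \cite{CLY2}, the scale $\lambda$ of the soliton and the parameter $b\approx-\lambda_s/\lambda$ obey $|b|\sim\lambda^\theta$ with $\theta<2$, while the conservation laws impose $|b|\lesssim\lambda^2$. These are incompatible as $\lambda\to0$. For gKdV one has $\theta=2$, and formally $\theta<2$ for all $d\ge2$ \cite{KRS}. The reason for the strict inequality is that the tail left by a soliton of varying size depends on $x'$, so it carries energy as well as mass.

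We keep this mechanism, but we do not derive the law of $b$. That would require showing that the remainder $\e$ disperses near the soliton, which is where the spectral property is used. We proceed as follows.

First, if the conclusion of Theorem~\ref{thm:apriori} fails, then $u$ stays close to the solitons. By monotonicity, the energy in a slab around the soliton converges, and we show that the limit is positive. So the energy flux out of the slab becomes negligible compared with $\delta^2$, where $\delta$ is the size of $\e$ in the slab.

Second, we differentiate the functional
\[
\big(\e,\partial_1^{-1}\Lambda Q\big)+\frac12\int y_1\e^2+\frac12\Big(\e,\partial_1^{-1}\big(y'\cdot\nabla'+\tfrac{d-1}2\big)\e\Big),
\]
suitably localized. Its derivative is a boundary term minus a quantity which dominates the \emph{energy} in the slab. Thus no spectral property is needed beyond the classical coercivity of the linearized operator.

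Third, the boundary term is the average of $u$ on the faces of the slab against a profile localized in $x'$. For $d\ge2$, it is small whenever the energy flux is small relative to the natural size of the mass flux. The energy flux is therefore at least of order $\delta^4$ per unit of rescaled time. Over a time $\delta^{-2}$, this contradicts the first step.

Several tools are borrowed. The local conservation laws go back to Kato \cite{Kato}, and their use as monotonicity formulas is due to Martel and Merle (see \cite{MM2}, and \cite{CMPS,FHRY} for the present equation). The first term of the functional comes from instability theory \cite{BSS,MM1,FHR}. For gKdV it is used together with the second term in \cite{MM1,DG}. The third term is the analogue of the transverse virial quantity for KP equations \cite{TF}. What we add is the combination of the three terms and the resulting bound on the energy flux.

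\subsection{Notation and conventions}
We write $\partial_j$ for the derivative in the $j$-th space variable, $\nabla'=(\partial_2,\dots,\partial_d)$, $\Delta'=\nabla'\cdot\nabla'$, and $(\cdot,\cdot)$ for the $L^2$ pairing. Unless stated otherwise, $c$, $C$ and implicit constants depend only on $d$. We fix
\[
q=\min\Big(1,\frac4d\Big),\qquad a=\frac q{10},\qquad\mbox{and an integer $k$ with } a(k-1)\ge5.
\]
We set $\Lambda=\frac d2+y\cdot\nabla$ and $\cL=-\Delta+1-pQ^{p-1}$, so that $\cL\Lambda Q=-2Q$. The function $Q$ and its derivatives decay exponentially. By \cite{W85,Kwong}, $(\cL g,g)\ge0$ when $(g,Q)=0$, and the kernel of $\cL$ is spanned by the $\partial_jQ$. On $Q^\perp$, the form therefore vanishes only on the span of $\Lambda Q$ and the $\partial_jQ$. It follows that, for $g\in H^1$,
\begin{align}
(\cL g,g)&\ge-C|(g,Q)|\,\|g\|_{L^2},\label{est:pos}\\
(\cL g,g)&\ge c\|g\|_{H^1}^2-C\big[(g,Q)^2+(g,\Lambda Q)^2+|(g,\nabla Q)|^2\big].\label{est:coer}
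\end{align}
Last, we define
\[
Ag(y)=\frac12\Big(\int_{-\infty}^{y_1}-\int_{y_1}^{\infty}\Big)g(r,y')\dd r
\quad\mbox{and}\quad\|g\|_*=\|g\|_{L^1_{y_1}L^2_{y'}}.
\]
The operator $A$ is antisymmetric, $\partial_1A=1$, and $|(g_1,Ag_2)|\le\|g_1\|_*\|g_2\|_*$.

\section{Preliminaries}

\subsection{Local conservation laws}
\begin{definition}\label{def:adm}
A distributional solution $u\in C(I;H^1)$ of \eqref{equ:ZK} is \emph{admissible} if it belongs to $L^2_{\rm loc}(I;H^2(\{|x_1|<R\}))$ for all $R>0$ and if, for any smooth $\phi=\phi(x_1)$ with $\phi'$ compactly supported,
\begin{align}
\frac{\dd}{\dd t}\int u^2\phi&=-\int\big(3(\partial_1u)^2+|\nabla'u|^2-2pF(u)\big)\phi'+\int u^2\phi''',\label{equ:mass}\\
\frac{\dd}{\dd t}\int e(u)\phi&=-\int\Big(\frac12(\Delta u+f(u))^2+|\nabla\partial_1u|^2-f'(u)(\partial_1u)^2\Big)\phi'\notag\\
&\quad+\frac12\int(\partial_1u)^2\phi'''.\label{equ:energy}
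\end{align}
\end{definition}

For smooth decaying solutions, both identities follow by integration by parts. Taking $\phi=1$ shows that $M$ and $E$ are conserved. If $\phi$ also depends on $t$ in a piecewise $C^1$ way, one adds $\int u^2\partial_t\phi$ and $\int e(u)\partial_t\phi$ to the right-hand sides.

\begin{lemma}\label{le:adm}
In the cases \eqref{equ:models}, the $H^1$ solutions of \cite{RV,LR,HK} are admissible.
\end{lemma}

\begin{proof}
Let $J$ be an interval of local existence, and let $P_j$ be the Littlewood-Paley projections. We have
\begin{equation}\label{est:kato}
\sum_{j\ge0}2^{4j}\|P_ju\|^2_{L^\infty_{x_1}L^2(J\times\R^{d-1})}<\infty.
\end{equation}
For $d=2,3$, this norm is part of the resolution space in \cite{RV,LR}. For $d=4$, the solution lies in $X^{1,b}$ for some $b>\frac12$ \cite{HK}, and \eqref{est:kato} follows by transference from the estimate $\|\nabla e^{-t\partial_1\Delta}g\|_{L^\infty_{x_1}L^2_{t,x'}}\lesssim\|g\|_{L^2}$.

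Let $S_R=\{R<x_1<R+1\}$. Multiply $u$ by a Schwartz function of $x_1-R$ with compactly supported Fourier transform, and use almost orthogonality. Then \eqref{est:kato} shows that $\sum_{j>n}P_ju\to0$ in $L^2(J;H^2(S_R))$ as $n\to\infty$, uniformly in $R$. The low frequencies lie in $L^2(J;H^2(\R^d))$. Hence
\begin{equation}\label{est:tail}
\|u\|_{L^2(J;H^2(S_R))}\ \mbox{is finite, and tends to $0$ as } |R|\to\infty.
\end{equation}

Let $u_n=\varrho_n*u$, where $\varrho_n$ is a compactly supported mollifier in $x$. Then $u_n$ solves \eqref{equ:ZK} with right-hand side $\partial_1r_n$, where $r_n=f(u_n)-\varrho_n*f(u)$. Since $d\le4$, the map $g\mapsto f(g)$ is continuous from $H^2(S_R)$ to $H^1(S_R)$, with $\|f(g)\|_{H^1}\lesssim\|g\|_{H^1}^{p-1}\|g\|_{H^2}$. By dominated convergence, $r_n\to0$ in $L^2(J;H^1(S_R))$. For compactly supported $\phi$, the identities for $u_n$ contain the extra terms
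\[
2(\partial_1r_n,u_n\phi)\quad\mbox{and}\quad-\big(\partial_1r_n,(\Delta u_n+f(u_n))\phi+\partial_1u_n\phi'\big),
\]
which tend to $0$ in $L^1(J)$. This gives \eqref{equ:mass}--\eqref{equ:energy} for such $\phi$. For general $\phi$, we cut it off in $R<|x_1|<R+1$ and let $R\to\infty$, using \eqref{est:tail}.
\end{proof}

\subsection{Geometrical decomposition of the flow}
We will prove Theorem~\ref{thm:apriori} by contradiction. After rescaling, \emph{we assume from now on that $u$ satisfies its hypotheses and that}
\begin{equation}\label{equ:trapped}
E(u)=1\quad\mbox{and}\quad\|\nabla u(t)\|_{L^2}^2>K\ \mbox{ on }[0,T).
\end{equation}
Here $K$ is large in terms of a small constant $\alpha>0$, which is chosen at the end and depends only on $d$. We set $\mu=M(Q)-M(u)\ge0$.

For $\|g\|_{H^1}\le1$, let $m=M(Q)-M(Q+g)$. Taylor expansion gives
\begin{equation}\label{equ:expand}
2(g,Q)=-m-\|g\|_{L^2}^2,\qquad 2E(Q+g)=(\cL g,g)+m+O\big(\|g\|_{H^1}^{2+q}\big).
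\end{equation}
If $m\ge0$ and $\|g\|_{H^1}$ is small, then \eqref{est:GN}, \eqref{est:coer} and \eqref{equ:expand} yield
\begin{equation}\label{est:static}
E(Q+g)\lesssim m+\|g\|_{H^1}^2\lesssim E(Q+g)+(g,\Lambda Q)^2+|(g,\nabla Q)|^2.
\end{equation}

\begin{lemma}\label{le:decom}
Up to replacing $u$ by $-u$ when $f$ is odd, there exist $C^1$ functions $\lambda:[0,T)\to(0,\alpha]$ and $z=(z_1,z'):[0,T)\to\R^d$ such that
\[
v(t,y)=\lambda^{\frac d2}u(t,\lambda y+z)\quad\mbox{and}\quad\e=v-Q
\]
satisfy $(\e,\Lambda Q)=|(\e,\nabla Q)|=0$ and the following properties.
\begin{enumerate}
\item \emph{Size of the remainder.} We have $\mu+\|\e\|_{H^1}^2\sim\lambda^2$.
\item \emph{Control of parameters.} With $s=\int_0^t\lambda^{-3}$ and $\mathbf e_1=(1,0,\dots,0)$,
\[
\Big|\frac{\lambda_s}\lambda\Big|+\Big|\frac{z_s}\lambda-\mathbf e_1\Big|\lesssim\|\e\|_{L^2}\lesssim\lambda.
\]
\item \emph{Time variables.} Both $s$ and $\tau=z_1(t)-z_1(0)$ increase to $\infty$ as $t\uparrow T$. Moreover, $\dd\tau\sim\lambda\,\dd s$ and $|\dd\lambda/\dd\tau|\lesssim\lambda$.
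\end{enumerate}
\end{lemma}

\begin{proof}
We use the compactness of optimizing sequences for \eqref{est:GN}, see \cite{W86}: if $M(g_n)\le M(Q)$ and $E(g_n)/\|\nabla g_n\|_{L^2}^2\to0$, then $g_n\to Q$ in $H^1$ up to scaling, translation and sign. For $f(u)=u^2$, the energy is at least the one associated with $|u|u$, so this still applies, and the minus sign is excluded because $E(-Q)>0$. By continuity, the sign does not depend on $t$.

The functions $\Lambda Q,\partial_1Q,\dots,\partial_dQ$ are mutually orthogonal. Hence the implicit function theorem provides $(\lambda,z)$, with $\|\e\|_{H^1}\le\alpha$ and $\lambda\sim\|\nabla u\|_{L^2}^{-1}$ small. Since $E(v)=\lambda^2$, (i) follows from \eqref{est:static}. For (ii), we pair the equation
\[
\partial_s\e=\partial_1\big(-\Delta\e+\e-f(v)+f(Q)\big)+\frac{\lambda_s}\lambda\Lambda v+\Big(\frac{z_s}\lambda-\mathbf e_1\Big)\cdot\nabla v
\]
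with $\Lambda Q$ and $\nabla Q$, and use $\int(|\e|+|\e|^p)e^{-c|y|}\lesssim\|\e\|_{L^2}$, which holds as $\|\e\|_{H^1}\le1$.

By (ii), $\lambda(s)^{-1}\le\lambda(0)^{-1}+Cs$. If $s$ were bounded, then $T=\int\lambda^3\dd s$ would be finite and $\|\nabla u\|_{L^2}$ would be bounded, contrary to our hypotheses. So $s\to\infty$, and then $\tau\sim\int\lambda\,\dd s\to\infty$. The rest of (iii) follows from (ii).
\end{proof}

We regard functions of $t$ as functions of $s$ or $\tau$ when convenient. We will need a bound on the potential energy in each hyperplane. Let $n(y_1)=\int\e^2\dd y'$, so that $n\lesssim\|\e\|_{H^1}^2\lesssim\lambda^2$. The Gagliardo-Nirenberg inequality in $\R^{d-1}$ and Young's inequality give
\[
\int|\e|^{p+1}\dd y'\lesssim n^{\frac1d}\,(n^2)^{\frac1d}\Big(\int|\nabla'\e|^2\dd y'\Big)^{1-\frac1d}\lesssim\lambda^{\frac2d}\int\big(|\nabla\e|^2+\lambda^2\e^2\big)\dd y'.
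\]
By the decay of $Q$, we deduce that
\begin{equation}\label{est:slice}
\int|v|^{p+1}\dd y'\lesssim\lambda^{\frac2d}\int\big(|\nabla v|^2+\lambda^2v^2\big)\dd y'+e^{-c|y_1|}.
\end{equation}

\subsection{Almost monotonicity of the mass and the energy}
Let $\psi$ be the smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$, with $\psi'(r)$ proportional to $\exp(-1/((r-1)(4-r)))$ on $(1,4)$. For $D>0$, we set $B=D/\lambda$ and
\begin{gather*}
\cM_\pm(t,D)=\int u^2\psi\Big(\pm\frac{x_1-z_1}D\Big),\qquad
\cE_\pm(t,D)=\int\big(e(u)+u^2\big)\psi\Big(\pm\frac{x_1-z_1}D\Big),\\
\cN(t,D)=\mu+\int\e^2+\int_{|y_1|\le B}|\nabla\e|^2.
\end{gather*}
With $\omega_\pm(y_1)=B^{-1}\psi'(\pm y_1/B)$, we define the fluxes
\[
\Phi^M_\pm=\int\big(|\nabla v|^2+v^2\big)\omega_\pm,\qquad
\Phi^E_\pm=\int\big((\Delta v+f(v))^2+|\nabla\partial_1v|^2+|\nabla v|^2\big)\omega_\pm.
\]
In the next two lemmas, $B_0$ is a large constant depending only on $d$.

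\begin{lemma}[Energy in a slab]\label{le:slab}
Let $B\ge B_0$.
\begin{enumerate}
\item Let $\zeta=\zeta(y_1)$ satisfy $0\le\zeta\le1$, $\zeta=1$ on $[-B,B]$ and $|\zeta'|\lesssim B^{-1}$. Set $\cN_\zeta=\mu+\int\e^2+\int\zeta^2|\nabla\e|^2$. Then
\[
c\,\cN_\zeta-Ce^{-cB}\le E(\zeta v)\le C\cN_\zeta+Ce^{-cB}.
\]
\item We have
\[
c\,\cN(t,D)-Ce^{-cB}\le\lambda^2\big(1-\cE_+(t,D)-\cE_-(t,D)\big)\le C\cN(t,4D)+Ce^{-cB}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). We apply \eqref{est:static} to $g=\zeta v-Q$, for which $m=\mu+\int(1-\zeta^2)v^2\ge0$. Up to errors $O(e^{-cB})$, the function $g$ equals $\zeta\e$ in $H^1$, it is orthogonal to $\Lambda Q$ and $\nabla Q$, and $m+\|g\|_{H^1}^2=\mu+\int\e^2+\int|\nabla(\zeta\e)|^2\sim\cN_\zeta$.

Proof of (ii). Let $\zeta=(1-\psi(y_1/B)-\psi(-y_1/B))^{1/2}$. Since $1-\psi\ge0$ has a bounded second derivative, $|\zeta'|\lesssim B^{-1}$. Using $E(u)=1$ and integrating by parts,
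\begin{align*}
\lambda^2(1-\cE_+-\cE_-)-E(\zeta v)
&=\int\Big(\frac14(\zeta^2)''-\frac12(\zeta')^2-\lambda^2(1-\zeta^2)\Big)v^2\\
&\quad-\int(\zeta^2-\zeta^{p+1})F(v).
\end{align*}
The integrands vanish for $|y_1|\le B$. By \eqref{est:slice}, the right-hand side is bounded in absolute value by $C(B^{-2}+\lambda^{2/d})\cN_\zeta+Ce^{-cB}$. We conclude by (i).
\end{proof}

\begin{lemma}[Almost monotonicity]\label{le:mono}
Let $D=D(\tau)$ be continuous and piecewise $C^1$ on an interval, with $|D'|\le\frac18$ and $D\ge B_0\lambda$. Then, along this path,
\begin{equation}\label{est:mono}
\pm\frac{\dd\cM_\pm}{\dd s}+\frac14\Phi^M_\pm\le CB^{-k}\quad\mbox{and}\quad
\pm\lambda^2\frac{\dd\cE_\pm}{\dd s}+\frac18\Phi^E_\pm\le CB^{-k}.
\end{equation}
In particular, $\pm\dd\cE_\pm/\dd\tau\le C\lambda^{k-3}D^{-k}$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_\pm$ and $\kappa=\frac{z_{1s}}{\lambda}\big(1+\frac{y_1}BD'\big)$. By Lemma~\ref{le:decom}, $\frac13\le\kappa\le2$ on the support of $\omega$. After rescaling, \eqref{equ:mass} and \eqref{equ:energy} read
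\[
\pm\frac{\dd\cM_\pm}{\dd s}=-\int\big(3(\partial_1v)^2+|\nabla'v|^2+\kappa v^2\big)\omega+\int v^2\omega''+2p\int F(v)\omega
\]
and
\begin{align*}
\pm\lambda^2\frac{\dd}{\dd s}(\cE_\pm-\cM_\pm)
&=-\int\Big(\frac12(\Delta v+f(v))^2+|\nabla\partial_1v|^2+\frac\kappa2|\nabla v|^2\Big)\omega\\
&\quad+\frac12\int(\partial_1v)^2\omega''+\int\big(f'(v)(\partial_1v)^2+\kappa F(v)\big)\omega.
\end{align*}
On $(1,4)$, we have $|\psi'''|+|(\sqrt{\psi'})'|^2\le C\varrho^{-4}\psi'$ with $\varrho=(r-1)(4-r)$. Where $C\varrho^{-4}>B$, this is $O(\varrho^{4k})=O(B^{-k})$. Hence
\[
|\omega''|+|(\sqrt\omega)'|^2\le B^{-1}\omega+CB^{-k}.
\]
Since $\|v\|_{H^1}\lesssim1$, this controls the terms containing $\omega''$. By \eqref{est:slice},
\[
\int|F(v)|\omega\lesssim\alpha^{\frac2d}\int\big(|\nabla v|^2+\lambda^2v^2\big)\omega+e^{-cB}.
\]
Last, by the H\"older and Sobolev inequalities,
\[
\int|f'(v)|(\partial_1v)^2\omega\lesssim\|v\|_{L^{p+1}(|y_1|\ge B)}^{p-1}\|\sqrt\omega\,\partial_1v\|_{H^1}^2\lesssim\big(\alpha+e^{-cB}\big)^{p-1}\big(\Phi^E_\pm+B^{-k}\big).
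\]
For $B_0$ large and $\alpha$ small, we obtain the first inequality in \eqref{est:mono}, and also
\[
\pm\lambda^2\frac{\dd}{\dd s}(\cE_\pm-\cM_\pm)+\frac18\Phi^E_\pm\le\frac{\lambda^2}4\Phi^M_\pm+CB^{-k}.
\]
Adding $\lambda^2$ times the first inequality completes the proof.
\end{proof}

\section{Lower bound on the radiated energy}\label{S:rad}

In this section, $C_0\ge1$ is given, and $\delta,\eta\in(0,1)$ are small parameters. Constants may depend on $C_0$, but not on $\delta$ or $\eta$. We consider a constant $D>0$ and an interval $I=[s_0,s_1]$, and we set $B=D/\lambda(s_0)$. We assume the following on $I$.
\begin{enumerate}
\item[(H1)] \emph{Scales.} $\frac14\le\lambda(s)/\lambda(s_0)\le4$ and $\frac12\delta^{-a}\le B\le2\delta^{-a}$.
\item[(H2)] \emph{Size.} $C_0^{-1}\delta^2\le\cN(s,D)\le\cN(s,3D)\le C_0\delta^2$.
\end{enumerate}
Note that $e^{-cB}$ is smaller than any fixed power of $\delta$. With the fluxes taken at distance $D$, we set
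\begin{equation}\label{equ:Phi}
\Phi=\Phi^M_++\Phi^M_-+\eta^{-1}\big(\Phi^E_++\Phi^E_-\big)\quad\mbox{and}\quad
\rho=B^{\frac12}\delta+\eta^{\frac16}\int_I\Phi^{\frac12}\dd s.
\end{equation}

\subsection{The localized solution}
We freeze the scale and the transverse position at time $s_0$. Let
\[
\nu=\frac{\lambda}{\lambda(s_0)},\qquad\xi=\frac{z'-z'(s_0)}{\lambda(s_0)},\qquad
g_{\nu,\xi}(y)=\nu^{-\frac d2}g\Big(\frac{y_1}\nu,\frac{y'-\xi}\nu\Big).
\]
We use the time $\sigma$ defined by $\dd\sigma=\nu^3\dd s$, so that $\dd\sigma\sim\dd s$. The function $U=v_{\nu,\xi}$ is a fixed rescaling of $u$, translated in $x_1$ by $z_1(t)$. It solves
\[
\partial_\sigma U=\partial_1(H+\gamma U),\qquad H=-\Delta U-f(U),\qquad\gamma=\nu^{-2}\frac{z_{1s}}\lambda=\nu^{-2}(1+O(\delta)).
\]
Let $\Sigma=\{2B<|y_1|<3B\}$. Since $\psi'\gtrsim1$ on $[2,3]$,
\begin{equation}\label{est:Sigma}
\int_\Sigma U^2\lesssim B\Phi\quad\mbox{and}\quad\int_\Sigma\big(H^2+|\nabla\partial_1U|^2+|\nabla U|^2\big)\lesssim\eta B\Phi.
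\end{equation}
By (H2) and the Gagliardo-Nirenberg inequality on $\Sigma$,
\[
\|f(U)\|_{L^2(\Sigma)}\lesssim\|U\|_{L^2(\Sigma)}^{p-1}\|U\|_{H^2(\Sigma)}\lesssim\delta^{p-1}\|U\|_{H^2(\Sigma)}.
\]
Writing $\Delta'U=-H-f(U)-\partial_1^2U$ and absorbing this term, we find for a.e.\ time
\begin{equation}\label{est:H2}
\|U\|_{H^2(\Sigma)}+\|f(U)\|_{L^2(\Sigma)}\lesssim B^{\frac12}\Phi^{\frac12}.
\end{equation}

Let $\zeta(y_1)=\zeta_0(y_1/B)$, where $\zeta_0:\R\to[0,1]$ is smooth, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. We set $w=\zeta U$ and $h=-\Delta w+w-f(w)$. Then
\begin{equation}\label{equ:w}
\partial_\sigma w=\partial_1\big(h+(\gamma-1)w+\cR_1\big)+\cR_0,
\end{equation}
where the errors, both supported in $\overline\Sigma$, are
\[
\cR_0=-\zeta'(H+\gamma U)\quad\mbox{and}\quad\cR_1=2\zeta'\partial_1U+\zeta''U+(\zeta^p-\zeta)f(U).
\]
From \eqref{est:Sigma}, \eqref{est:H2} and (H2), we have
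\begin{gather}
\|\cR_0\|_*\lesssim\Phi^{\frac12},\qquad\|\cR_1\|_{L^2}\lesssim B^{\frac12}\Phi^{\frac12},\label{est:R}\\
\|w-Q_{\nu,\xi}\|_{H^1}\lesssim\delta,\qquad\|w-Q_{\nu,\xi}\|_*\lesssim B^{\frac12}\delta.\label{est:wQ}
\end{gather}
Against functions localized in $y'$, the term $\cR_0$ obeys a better bound. This is the step that has no analogue for $d=1$.

\begin{lemma}\label{le:trans}
If $\sup_{y_1}\|\varphi(y_1,\cdot)\|_{L^1\cap L^2(\R^{d-1})}\lesssim1$, then $|(\cR_0,\varphi)|\lesssim\eta^{\frac16}\Phi^{\frac12}$.
\end{lemma}

\begin{proof}
Fix $y_1$, and split the transverse frequencies at $r\in(0,1)$. The Fourier transform of $\varphi(y_1,\cdot)$ is bounded and $d-1\ge1$, so
\[
\Big|\int U\varphi\,\dd y'\Big|\lesssim r^{\frac12}\|U\|_{L^2_{y'}}+r^{-1}\|\nabla'U\|_{L^2_{y'}}.
\]
Since $\|\zeta'\|_{L^2(\R)}\lesssim B^{-1/2}$, estimate \eqref{est:Sigma} gives $|(\cR_0,\varphi)|\lesssim(\eta^{1/2}+r^{1/2}+r^{-1}\eta^{1/2})\Phi^{1/2}$. We take $r=\eta^{1/3}$.
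\end{proof}

\begin{lemma}[Refined control of parameters]\label{le:param}
There exists $\rho_0>0$ such that, if $\rho\le\rho_0$, then $|\nu-1|+|\xi|\lesssim\rho$ on $I$.
\end{lemma}

\begin{proof}
Let $\varphi_1(y')=\int\Lambda Q\,\dd y_1$ and $\varphi_j(y')=\int\partial_jQ\,\dd y_1$ for $2\le j\le d$. By parity, these functions are mutually orthogonal in $L^2(\R^{d-1})$. They are nonzero, since $\int\varphi_1\dd y'=-\frac d2\int Q$ and $\int y_j\varphi_j\dd y'=-\int Q$. The differential at $(1,0)$ of the map
\[
\Theta(\nu,\xi)=\big((Q_{\nu,\xi},\varphi_j)\big)_{1\le j\le d}
\]
is minus their Gram matrix. Hence $\Theta$ is bi-Lipschitz near $(1,0)$.

As $\varphi_j$ does not depend on $y_1$, equation \eqref{equ:w} gives $\frac{\dd}{\dd\sigma}(w,\varphi_j)=(\cR_0,\varphi_j)$. By Lemma~\ref{le:trans} and \eqref{est:wQ}, we get $|\Theta(\nu,\xi)-\Theta(1,0)|\lesssim\rho$ on $I$. Since $(\nu,\xi)=(1,0)$ at $s_0$, a continuity argument completes the proof.
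\end{proof}

\subsection{The virial functional}
Let $\chi$ be a smooth convex radial function on $\R^{d-1}$, equal to $\frac12|y'|^2$ for $|y'|\le1$ and affine in $|y'|$ for $|y'|\ge2$. We set
\[
X(y')=B\,(\nabla\chi)(y'/B)\quad\mbox{and}\quad\Gamma=X\cdot\nabla'+\frac12\dv X.
\]
Then $X=y'$ for $|y'|\le B$, and the matrix $\nabla'X$ is bounded and nonnegative. Moreover, $|X|\lesssim B$ and $|\Delta'\dv X|\lesssim B^{-2}$. The operators $\Gamma$ and $A$ are antisymmetric and commute, so $A\Gamma$ is symmetric. We define
\[
V(g)=\frac12\int y_1g^2+\frac12(g,A\Gamma g)-\frac12(g,AQ),\qquad Z(g)=\partial_1(y_1g)+\Gamma g-\frac12Q.
\]
The gradient of $V$ at $g$ is $AZ(g)$. Note that $Z(Q)=\Lambda Q$ for $|y'|\le B$.

\begin{proposition}\label{prop:rad}
There exist $\eta_0,\delta_0>0$, depending only on $d$ and $C_0$, such that the following holds for $\eta\le\eta_0$ and $\delta\le\delta_0$. If \textup{(H1)--(H2)} hold and $|I|=\delta^{-1-a}$, then
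\[
\int_I\Phi\,\dd s>2C_0\,\delta^4|I|.
\]
\end{proposition}

\begin{proof}
Assume the contrary. By the Cauchy-Schwarz inequality,
\begin{equation}\label{est:rho}
\int_I\Phi^{\frac12}\dd s\lesssim B\delta\quad\mbox{and}\quad\rho\lesssim\big(B^{-\frac12}+\eta^{\frac16}\big)B\delta.
\end{equation}
In particular Lemma~\ref{le:param} applies. Since $a=q/10$, we also have
\begin{equation}\label{est:small}
\rho^3\le\rho^{2+q}\lesssim B^{-2}\delta^2\quad\mbox{and}\quad B^{\frac32}\rho\lesssim B^{-1}.
\end{equation}

{\it Step 1. Bounds on the functional.} Let $g=w-Q$ and $Z=Z(w)$. By Lemma~\ref{le:param} and \eqref{est:wQ},
\begin{equation}\label{est:g}
\|g\|_{H^1}+\|g\|_*+|\gamma-1|\lesssim\rho\quad\mbox{and}\quad\|g\|_{L^2(|y'|\ge B/2)}\lesssim\delta.
\end{equation}
We have $Z-Z(Q)=\partial_1(y_1g)+\Gamma g$, and $g=-Q$ for $|y_1|\ge3B$. Therefore
\begin{equation}\label{est:Z}
\|Z-\Lambda Q\|_{L^2}\lesssim B\rho\quad\mbox{and}\quad\|Z-\Lambda Q\|_*\lesssim B^{\frac32}\rho.
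\end{equation}
Since $V$ is a polynomial of degree two,
\begin{equation}\label{est:V}
|V(w)-V(Q)|=\frac12\big|\big(g,A(Z+Z(Q))\big)\big|\lesssim\rho.
\end{equation}
Last, $m=M(Q)-M(w)=\mu+\int(1-\zeta^2)U^2$ satisfies $0\le m\lesssim\delta^2$. So \eqref{equ:expand} gives
\begin{equation}\label{est:gQ}
|(g,Q)|\lesssim\rho^2\quad\mbox{and}\quad(\cL g,g)=2E(w)-m+O(\rho^{2+q}).
\end{equation}

{\it Step 2. Time derivative.} By admissibility, $w\in C_\sigma H^1\cap L^2_\sigma H^2$ and $\partial_\sigma w\in L^2_\sigma H^{-1}$. On functions supported in $|y_1|\le3B$, the bilinear form associated with $V$ is bounded on $H^1\times H^1$ and on $H^{-1}\times H^2$. Mollifying in time, we see that $V(w)$ is absolutely continuous, with derivative $(\partial_\sigma w,AZ)$. By \eqref{equ:w},
\[
\frac{\dd}{\dd\sigma}V(w)=-(h,Z)-(\gamma-1)(w,Z)-(\cR_1,Z)+(\cR_0,AZ).
\]
First, $(w,Z)=\frac12(w,g)=O(\rho^2)$ by \eqref{est:g} and \eqref{est:gQ}. Second, Lemma~\ref{le:trans} gives $|(\cR_0,A\Lambda Q)|\lesssim\eta^{1/6}\Phi^{1/2}$. Third, $\Lambda Q$ is exponentially small on $\Sigma$, so \eqref{est:R} and \eqref{est:Z} give
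\[
|(\cR_1,Z)|+\big|\big(\cR_0,A(Z-\Lambda Q)\big)\big|\lesssim B^{\frac32}\rho\,\Phi^{\frac12}.
\]
In view of \eqref{est:small}, we obtain
\begin{equation}\label{est:dV}
\frac{\dd}{\dd\sigma}V(w)\le-(h,Z)+CB^{-2}\delta^2+C\big(\eta^{\frac16}+B^{-1}\big)\Phi^{\frac12}.
\end{equation}

{\it Step 3. Coercivity.} We claim that
\begin{equation}\label{est:hZ}
(h,Z)\ge E(w)-CB^{-2}\delta^2.
\end{equation}
Integrating by parts, we find
\begin{align*}
(h,\partial_1(y_1w))&=\frac12\int\big(3(\partial_1w)^2+|\nabla'w|^2+w^2\big)-p\int F(w),\\
(h,\Gamma w)&=\int(\nabla'X)\nabla'w\cdot\nabla'w-\frac14\int(\Delta'\dv X)w^2-\frac2d\int(\dv X)F(w).
\end{align*}
If $X$ is replaced by $y'$, the sum of the right-hand sides is
\[
\frac32\int|\nabla w|^2+\frac12\int w^2-\Big(3+\frac2d\Big)\int F(w)=2E(w)+\frac12(h,w).
\]
Since $X=y'$ for $|y'|\le B$ and $\nabla'X\ge0$, it follows that
\[
(h,Z)\ge2E(w)+\frac12(h,g)-\int_{|y'|\ge B}\big(|\nabla w|^2+CB^{-2}w^2+C|w|^{p+1}\big).
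\]
By Taylor expansion, $(h,g)=(\cL g,g)+O(\rho^{2+q})$. For $|y'|\ge B$, we may replace $w$ by $g$ up to exponentially small errors. Using \eqref{est:small}, \eqref{est:g} and $p+1\ge2+q$,
\begin{equation}\label{est:hZ1}
(h,Z)\ge2E(w)+\frac12(\cL g,g)-\int_{|y'|\ge B}|\nabla g|^2-CB^{-2}\delta^2.
\end{equation}

To control the last integral, take smooth functions $\theta_1,\theta_2$ of $y'$ with $\theta_1^2+\theta_2^2=1$ and $|\nabla\theta_i|\lesssim B^{-1}$, such that $\theta_1=1$ for $|y'|\le B/2$ and $\theta_2=1$ for $|y'|\ge B$. Then
\[
(\cL g,g)=(\cL\theta_1g,\theta_1g)+(\cL\theta_2g,\theta_2g)-\int\big(|\nabla\theta_1|^2+|\nabla\theta_2|^2\big)g^2.
\]
The first term on the right is at least $-C\rho^3$, by \eqref{est:pos} and \eqref{est:gQ}. The second is at least $\int_{|y'|\ge B}|\nabla g|^2$, since $pQ^{p-1}\le1$ on the support of $\theta_2$. The third is $O(B^{-2}\delta^2)$ by \eqref{est:g}. Hence
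\[
\int_{|y'|\ge B}|\nabla g|^2\le(\cL g,g)+CB^{-2}\delta^2.
\]
Inserting this in \eqref{est:hZ1}, and using \eqref{est:gQ} and $m\ge0$, we get
\[
(h,Z)\ge2E(w)-\frac12(\cL g,g)-CB^{-2}\delta^2\ge E(w)-CB^{-2}\delta^2.
\]
This proves \eqref{est:hZ}.

\smallskip
{\it Step 4. Conclusion.} We have $E(w)=\nu^{-2}E(\zeta(\nu\,\cdot)v)$. So Lemma~\ref{le:slab}(i) and (H2) give $E(w)\gtrsim\delta^2$. We integrate \eqref{est:dV} over $I$, whose length in $\sigma$ is comparable to $B/\delta$. By \eqref{est:rho}, \eqref{est:V} and \eqref{est:hZ},
\[
B\delta\lesssim\big(B^{-\frac12}+\eta^{\frac16}\big)B\delta.
\]
This is impossible if $\eta_0$ and $\delta_0$ are small enough.
\end{proof}

\section{End of the proof for Theorems~\ref{thm:main} and~\ref{thm:apriori}}

\subsection{Main properties of trapped solutions}
We return to the solution $u$ satisfying \eqref{equ:trapped}. Let $\lambda_\infty=\limsup_{\tau\to\infty}\lambda(\tau)\ge0$. For each $n\ge1$, we choose $\tau_n\ge n$ with $\lambda(\tau_n)\ge\frac12\sup_{\tau\ge n}\lambda(\tau)$. Writing $\lambda_n=\lambda(\tau_n)$ and $s_n=s(\tau_n)$, we have
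\begin{equation}\label{equ:taun}
\lambda(\tau)\le2\lambda_n\ \mbox{ for all }\tau\ge\tau_n,\quad\mbox{and}\quad\lambda_n\ge\frac12\lambda_\infty.
\end{equation}
We will apply Lemma~\ref{le:mono} along the paths
\[
D_*(\tau)=1+\frac\tau{16}\quad\mbox{and}\quad D_{\tau_0,D_0}(\tau)=D_0+\frac18|\tau-\tau_0|,\quad\mbox{where } D_0\ge B_0\lambda(\tau_0).
\]
Since $\lambda\le\alpha$ and $|\dd\lambda/\dd\tau|\lesssim\alpha$, both satisfy its hypotheses on $[0,\infty)$.

\begin{proposition}[Positive limit of the local energy]\label{prop:limit}
The limits $\cE_\pm^\infty=\lim_{\tau\to\infty}\cE_\pm(\tau,D_*(\tau))$ exist, and $\cE_0=1-\cE_+^\infty-\cE_-^\infty$ satisfies $0<\cE_0\lesssim1$.
\end{proposition}

\begin{proof}
{\it Step 1. Existence of the limits.} Along $D_*$, Lemma~\ref{le:decom}(i) gives $|\cE_\pm|\lesssim1$. By Lemma~\ref{le:mono}, $\pm\cE_\pm$ is nonincreasing up to the integrable error $CD_*^{-k}$. So the limits exist and $\cE_0\lesssim1$. Next, we integrate over $[0,\tau_0]$ along $D_{\tau_0,D_*(\tau_0)}$ to obtain
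\[
\cE_+(\tau_0,D_*(\tau_0))\le\cE_+\Big(0,D_*(\tau_0)+\frac{\tau_0}8\Big)+CD_*(\tau_0)^{1-k}.
\]
As $u(0)\in H^1$, the right-hand side tends to $0$ when $\tau_0\to\infty$. Hence $\cE_+^\infty\le0$. Finally, Lemma~\ref{le:slab}(ii) along $D_*$ gives
\[
\limsup_{\tau\to\infty}\lambda^{-2}\|\e\|_{L^2}^2\le C\cE_0.
\]
In particular, $\cE_0\ge0$.

\smallskip
{\it Step 2. Positivity.} Assume that $\cE_0=0$. By Step 1, $\cE_-^\infty\ge1$ and $\|\e(\tau)\|_{L^2}\to0$. Let $R\ge1$. Along the path $D_{\tau_n,R}$, we have $\cM_-\ge0$ and $\cM_-\to0$ as $\tau\to\infty$. So \eqref{est:mono} and \eqref{equ:taun} give, along this path,
\[
\int_{s_n}^\infty\Phi^M_-\dd s\lesssim\int_{\tau_n}^\infty\lambda^{k-1}D_{\tau_n,R}^{-k}\,\dd\tau\lesssim\Big(\frac{\lambda_n}R\Big)^{k-1}.
\]
For $s\in[s_n,s_n+1]$, we have $\lambda\sim\lambda_n$ and $R\le D_{\tau_n,R}\le\frac{11}{10}R$. Therefore $\omega_-\gtrsim\lambda_n/R$ on the set $\{\frac32R\le-\lambda y_1\le3R\}$. Let $R_n=\frac12D_*(\tau_n)$, with $n$ large. Summing over $R=2^jR_n$ for $j\ge0$, we find
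\[
\int_{s_n}^{s_n+1}\int_{\lambda y_1\le-\frac32R_n}\big(|\nabla v|^2+v^2\big)\dd y\,\dd s\lesssim\Big(\frac{\lambda_n}{R_n}\Big)^{k-2}.
\]
This region contains the support of the weight in $\cE_-(\tau,D_*(\tau))$. Using \eqref{est:slice},
\[
\int_{s_n}^{s_n+1}\cE_-(\tau,D_*(\tau))\,\dd s\le C\lambda_n^{k-4}R_n^{2-k}\to0\quad\mbox{as }n\to\infty.
\]
Thus $\cE_-^\infty\le0$, which is a contradiction.
\end{proof}

\begin{proposition}[Convergence close to the soliton]\label{prop:near}
If $\lambda(\tau_0)\ge\frac14\lambda_\infty$ and $B_0\lambda(\tau_0)\le D_0\le D_*(\tau_0)$, then
\[
|\cE_\pm(\tau_0,D_0)-\cE_\pm^\infty|\le\frac C{\lambda(\tau_0)^2}\Big(\frac{\lambda(\tau_0)}{D_0}\Big)^{k-1}+o(1),
\]
where $o(1)\to0$ as $\tau_0\to\infty$, uniformly in $D_0$.
\end{proposition}

\begin{proof}
For $\tau_0$ large, the path $D=D_{\tau_0,D_0}$ meets $D_*$ at times $\tau'\le\tau_0\le\tau''$, with $\tau'\ge\frac23\tau_0-6$. At these times, $\cE_\pm=\cE_\pm^\infty+o(1)$. Applying Lemma~\ref{le:mono} on $[\tau',\tau_0]$ and on $[\tau_0,\tau'']$, we get
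\[
|\cE_\pm(\tau_0,D_0)-\cE_\pm^\infty|\le C\int_{\tau'}^{\tau''}\lambda^{k-3}D^{-k}\dd\tau+o(1).
\]
For $|\tau-\tau_0|\le1$, Lemma~\ref{le:decom}(iii) gives $\lambda\lesssim\lambda(\tau_0)$. For the other $\tau\ge\tau'$, we have $D\ge\frac18|\tau-\tau_0|\ge\frac18$ and $\lambda\le\lambda_\infty+o(1)\le4\lambda(\tau_0)+o(1)$. So the integral is at most $C\lambda(\tau_0)^{k-3}D_0^{1-k}+o(1)$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
We show that \eqref{equ:trapped} is impossible when $\alpha$ is small enough. Below, $o(1)$ refers to the limit $n\to\infty$.

\smallskip
{\it Step 1. Entering the regime of Section~\ref{S:rad}.} Set
\[
\delta=\lambda_n\sqrt{\cE_0}\quad\mbox{and}\quad D=\delta^{-a}\lambda_n.
\]
By Proposition~\ref{prop:limit}, $0<\delta\lesssim\alpha$, and $D=\cE_0^{-a/2}\lambda_n^{1-a}$ is bounded independently of $n$. Let $J=[s_n,s_n+S]$, where $S\le\delta^{-2}$ is the largest number such that $\frac12\le\lambda/\lambda_n\le2$ on $J$.

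For $n$ large, Proposition~\ref{prop:near} applies to all $s\in J$ and $D_0\in[\frac14D,3D]$, thanks to \eqref{equ:taun}. Since $a(k-1)\ge5$ and $\cE_0>0$ does not depend on $n$, it gives
\begin{equation}\label{est:Eclose}
\lambda_n^2|\cE_\pm(s,D_0)-\cE_\pm^\infty|\le\big(C\delta^3+o(1)\big)\delta^2.
\end{equation}
Therefore $\lambda^2(1-\cE_+-\cE_-)\sim\delta^2$ for these $(s,D_0)$. By Lemma~\ref{le:slab}(ii) with $D_0=\frac14D$ and $D_0=3D$,
\[
\delta^2\lesssim\cN(s,D)\le\cN(s,3D)\lesssim\delta^2\quad\mbox{on }J.
\]
In particular, $0\le\cM_\pm(s,D)\lesssim\delta^2$. We now integrate \eqref{est:mono} over $J$ with $D$ constant. The error terms contribute $O(\delta^{-2}\delta^5)$, and so, using \eqref{est:Eclose},
\[
\int_J\Phi^M_\pm\dd s\lesssim\delta^2\quad\mbox{and}\quad\int_J\Phi^E_\pm\dd s\lesssim\big(\delta+o(1)\big)\delta^2.
\]
Consequently, there exists $C_0\ge1$, depending only on $d$, with the following property. For any $\eta\in(0,1)$, if $\alpha$ is small in terms of $\eta$ and $n$ is large, then (H1)--(H2) hold on every subinterval of $J$, and the function $\Phi$ in \eqref{equ:Phi} satisfies
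\begin{equation}\label{est:total}
\int_J\Phi\,\dd s\le C_0\delta^2.
\end{equation}

{\it Step 2. Control of the scale.} On $J$, estimate \eqref{est:total} and $S\le\delta^{-2}$ give
\[
\rho\le\delta^{1-\frac a2}+\eta^{\frac16}C_0^{\frac12}.
\]
We fix $\eta\le\eta_0$, and then $\alpha$, so small that $\delta\le\delta_0$ and that Lemma~\ref{le:param} yields $|\lambda/\lambda_n-1|\le\frac14$ on $J$. These choices, and hence $K$, depend only on $d$. Since $s$ ranges over $[0,\infty)$, the maximality of $S$ forces $S=\delta^{-2}$.

\smallskip
{\it Step 3. Conclusion.} The interval $J$ contains at least $\frac12\delta^{a-1}$ nonoverlapping intervals of length $\delta^{-1-a}$. On each of them, the integral of $\Phi$ exceeds $2C_0\delta^{3-a}$ by Proposition~\ref{prop:rad}. Summing, we obtain $\int_J\Phi\,\dd s>C_0\delta^2$, which contradicts \eqref{est:total}. The theorem follows with $K_d=K$.
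\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{est:GN}, $E(u_0)\ge0$. If $E(u_0)=0$, then uniqueness shows that $u$ is zero or a soliton, and there is nothing to prove. Let $E(u_0)>0$, and let $T$ be the maximal forward time of existence. By Lemma~\ref{le:adm} and the blow-up criterion, Theorem~\ref{thm:apriori} applies on $[t_0,T)$ for every $t_0\in[0,T)$. Hence
\[
\liminf_{t\uparrow T}\|\nabla u(t)\|_{L^2}^2\le K_dE(u_0).
\]
The blow-up criterion now gives $T=\infty$. Negative times are handled by the symmetry $u(t,x)\mapsto u(-t,-x)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSS} J. L. Bona, P. E. Souganidis and W. A. Strauss. Stability and instability of solitary waves of Korteweg-de Vries type. Proc. Roy. Soc. London Ser. A 411 (1987).

\bibitem{BGMY} F. Bozgan, T.-E. Ghoul, N. Masmoudi and K. Yang. Blow-up dynamics for the $L^2$ critical case of the 2D Zakharov-Kuznetsov equation. arXiv:2406.06568.

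\bibitem{CLY1} G. Chen, Y. Lan and X. Yuan. On the near soliton dynamics for the 2D cubic Zakharov-Kuznetsov equations. arXiv:2407.00300.

\bibitem{CLY2} G. Chen, Y. Lan and X. Yuan. Nonexistence of minimal mass blow-up solution for the 2D cubic Zakharov-Kuznetsov equation. arXiv:2412.02131.

\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson. Asymptotic stability of high-dimensional Zakharov-Kuznetsov solitons. Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{DG} B. Dodson and C. Gavrus. Instability of the soliton for the focusing, mass-critical generalized KdV equation. arXiv:2012.00929.

\bibitem{FHR} L. G. Farah, J. Holmer and S. Roudenko. Instability of solitons in the 2d cubic Zakharov-Kuznetsov equation. arXiv:1711.05907.

\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang. Blow-up in finite or infinite time of the 2D cubic Zakharov-Kuznetsov equation. arXiv:1810.05121.

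\bibitem{HK} S. Herr and S. Kinoshita. Subcritical well-posedness results for the Zakharov-Kuznetsov equation in dimension three and higher. Ann. Inst. Fourier 73 (2023). arXiv:2001.09047.

\bibitem{HR} J. Holmer and S. Roudenko. Spectral property for the 2D Zakharov-Kuznetsov equation. arXiv:2605.27341.

\bibitem{Kato} T. Kato. On the Cauchy problem for the (generalized) Korteweg-de Vries equation. Adv. Math. Suppl. Stud. 8, Academic Press, 1983.

\bibitem{KRS} C. Klein, S. Roudenko and N. Stoilov. The 3D critical Zakharov-Kuznetsov equation: blow-up and soliton dynamics. arXiv:2608.15086.

\bibitem{Kwong} M. K. Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. Arch. Ration. Mech. Anal. 105 (1989).

\bibitem{LY} Y. Lan and X. Yuan. Construction of blow-up solution with minimal mass for 2D cubic Zakharov-Kuznetsov equation. arXiv:2508.16960.

\bibitem{LR} F. Linares and J. P. G. Ramos. The Cauchy problem for the $L^2$-critical generalized Zakharov-Kuznetsov equation in dimension 3. Comm. Partial Differential Equations 46 (2021). arXiv:2005.12482.

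\bibitem{MM1} Y. Martel and F. Merle. Instability of solitons for the critical generalized Korteweg-de Vries equation. Geom. Funct. Anal. 11 (2001).

\bibitem{MM2} Y. Martel and F. Merle. Nonexistence of blow-up solution with minimal $L^2$-mass for the critical gKdV equation. Duke Math. J. 115 (2002).

\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el. Blow up for the critical gKdV equation. II: Minimal mass dynamics. J. Eur. Math. Soc. 17 (2015).

\bibitem{Merle} F. Merle. Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power. Duke Math. J. 69 (1993).

\bibitem{RV} F. Ribaud and S. Vento. A note on the Cauchy problem for the 2D generalized Zakharov-Kuznetsov equations. C. R. Math. Acad. Sci. Paris 350 (2012).

\bibitem{TF} S. K. Turitsyn and G. E. Falkovich. Stability of magnetoelastic solitons and self-focusing of sound in antiferromagnets. Sov. Phys. JETP 62 (1985).

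\bibitem{W83} M. I. Weinstein. Nonlinear Schr\"odinger equations and sharp interpolation estimates. Comm. Math. Phys. 87 (1983).

\bibitem{W85} M. I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. SIAM J. Math. Anal. 16 (1985).

\bibitem{W86} M. I. Weinstein. On the structure and formation of singularities in solutions to nonlinear dispersive evolution equations. Comm. Partial Differential Equations 11 (1986).

\end{thebibliography}

\end{document}
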